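# Dedekind's conjecture and the modularity of Calabi–Yau threefolds with $b_3=4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\zeta_K(s)/\zeta_F(s)$ is entire for every finite extension $K$ of a totally real field $F$. For $F=\mathbb Q$ this is Dedekind's conjecture. On the way we prove that every Calabi–Yau threefold over $F$ with $b_3=4$ is modular. The tools are a non-solvable base change, a converse theorem which needs only cohomological twists, and a summation formula which carries zeros from totally real fields to fields of any signature.

*MSC:* 11R42, 11F70, 11F80, 14J32. *Keywords:* Dedekind's conjecture, Calabi–Yau threefold, base change, converse theorem.

## 1 Introduction

The third cohomology of a Calabi–Yau threefold over $\mathbb Q$ is expected to be automorphic. For rigid threefolds this follows from Serre's conjecture ([KW], [GY]). The next case is $b_3=4$. Dieulefait, Pacetti and Schütt [DPS] settled it for the Consani–Scholten quintic, whose Galois representation is induced from $\mathbb Q(\sqrt5)$, and further examples have been treated since ([CSvS], [Du]). In general, Patrikis and Taylor [PT] proved automorphy over some totally real extension. Its Galois group cannot be controlled, so to return to $\mathbb Q$ one must understand representations induced from non-solvable extensions.

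The oldest question about such representations concerns the one induced from the trivial character. Dedekind's conjecture says that $\zeta(s)$ divides $\zeta_K(s)$ for every number field $K$. Aramata and Brauer proved this for Galois extensions, and Uchida and van der Waall for extensions with solvable Galois closure. Following Jacquet and Zagier [JZ], Yang [Ya] showed that it would follow from the holomorphy of adjoint $L$-functions for $\mathrm{GL}_n$. Our main result is the following.

**Theorem 1.1.** *Let $F$ be totally real and let $K/F$ be any finite extension. Then $\zeta_K(s)/\zeta_F(s)$ is entire.*

There is no condition on the degree, Galois group or signature of $K$. The first part of the proof also answers the modularity question.

**Theorem 1.2.** *Let $F$ be totally real. Every pure, regular, totally odd, essentially self-dual weakly compatible system of representations of $G_F$ is a sum of systems attached to regular algebraic cuspidal representations of groups $\mathrm{GL}_{n_j}(\mathbb A_F)$.*

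**Corollary 1.3.** *Let $X/F$ be a smooth projective threefold with $h^{3,0}=h^{2,1}=1$. The semisimplification of $H^3(X_{\bar F},\mathbb Q_\ell)$ comes from one cuspidal representation of $\mathrm{GL}_4(\mathbb A_F)$ or from two of $\mathrm{GL}_2(\mathbb A_F)$. Its $L$-function is entire.*

**Remark 1.4.** Two of the results we quote, [BCGP] and [CW], are used in preprint form. Mok's base change [Mok] is needed only for generic cusp forms, for which see also [KK]. We do not prove Artin's conjecture in arbitrary signature, and we say nothing about threefolds with $h^{2,1}\ge2$.

The proof has three parts.

Section 2 establishes base change in prime rank along extensions of CM fields. Propagating base change through congruences is Dieulefait's method [Di]. Deducing the congruences from the connectedness of a Hecke algebra was proposed by Dieulefait and Pacetti [DP], after an argument of Mazur. We obtain connectedness in higher rank from the Eichler–Kneser theorem on definite lattices. Our auxiliary primes play the role of the good-dihedral primes of [KW].

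The converse theorem of Cogdell and Piatetski-Shapiro [CPS] requires twists by all cusp forms, and congruences cannot reach these. In Section 3 we show that cohomological twists suffice.

Section 4 combines the two to prove Theorem 1.2 and the totally real case of Theorem 1.1. A Lie algebra form of the Jacquet–Zagier formula then removes the condition on the signature. Two analytic lemmas are proved in the appendices.

We use the language of [BLGGT]. We use freely that regular algebraic polarizable cuspidal representations are tempered and satisfy local-global compatibility everywhere ([BLGGT, Theorem 2.1.1], [Ca]). We also use solvable base change and descent ([AC], [BLGGT, Lemma 2.2.2]). Other notation is local to each section.

## 2 Base change along a non-solvable extension

A *form* is a regular algebraic conjugate self-dual cuspidal representation $\pi$ of $\mathrm{GL}_m$ over a CM field. We write $r_p(\pi)$ for its $p$-adic representation and $\bar r_p(\pi)$ for the semisimplified reduction. Weight $0$ means Hodge–Tate weights $0,\dots,m-1$. The aim of this section is the following result.

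**Theorem 2.1.** *Let $m\ge7$ be prime. Let $E\subset K$ be CM fields containing an imaginary quadratic field $E_0$, such that the only roots of unity in $K$ are $\pm1$. Let $\tau$ be a form over $E$ which is supercuspidal at a place that splits completely in $K$. Then $r_p(\tau)|_{G_K}$ is automorphic.*

### 2.1 Setup

We say that $\pi$ *lifts* if $r_p(\pi)|_{G_K}$ is automorphic. This does not depend on $p$ and is invariant under $\mathrm{Aut}(\mathbb C)$. It is unaffected by a solvable totally real base change of $E$ and $K$ which preserves irreducibility.

A finite group $H\subset\mathrm{GL}_m(k)$, $k=\bar{\mathbb F}_p$, is *adequate* if $H^1(H,k)=H^1(H,\mathfrak{gl}_m/k)=0$ and its semisimple elements span $\mathfrak{gl}_m$. For $p>2m+2$ this follows from irreducibility [BLGGT, Proposition 2.1.2]. We quote three automorphy lifting theorems in the form we need.

**Theorem 2.2.** *Let $\pi,\pi'$ be forms with the same residual representation $\bar r$ modulo $p$, irreducible on $G_{K(\zeta_p)}$. If $\pi$ lifts, so does $\pi'$, in each of the following cases.*

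(a) *$p>2m+2$, and both are potentially diagonalizable above $p$, for instance Fontaine–Laffaille* [BLGGT, Theorem 4.2.1].

(b) *$p>2m+2$, both are potentially crystalline above $p$, and at each finite place they potentially lie on the same component of the deformation ring* [BLGGT, Theorem 2.3.1].

(c) *Both have weight $0$ and are Steinberg, hence ordinary, above $p$, and $\bar r(G_{K(\zeta_p)})$ is adequate and contains a regular semisimple element* [BCGP, Theorem 5.7.14]; *for odd $p$ see also* [Th].

In (c) no condition at infinity is needed for $p=2$, because $m$ is odd.

Call $p$ *good* for $\pi$ if $p>2m+2$ splits in $E_0$, $r_p(\pi)$ is potentially diagonalizable, and $\bar r_p(\pi)$ is irreducible on $G_{K(\zeta_p)}$. Suppose that every $r_p(\pi)$ is irreducible on $G_K$, as happens if $\pi$ has a Steinberg place. Then the primes split in $E_0$ are good outside a set of density zero [BLGGT, Proposition 5.3.2]. Combining [BLGGT, Theorem 4.4.1] with (a) gives the next lemma.

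**Lemma 2.3.** *Let $p$ be good for $\pi$. Choose lifts of $\bar r_p(\pi)$ at finitely many split places, including those above $p$ and those where it ramifies. Assume that they are regular and potentially diagonalizable above $p$, and generic elsewhere. Then there is a congruent form $\pi'$ with their weights, inertial types and monodromy, unramified at all other places. It lifts if and only if $\pi$ does.*

Identify the tame characters of the inertia group of $\mathbb Q_p$ with $\mathbb Z_{(p)}\cap[0,1)$.

**Theorem 2.4** ([LLLM, Theorem 7.3.2]). *There is a non-zero $P\in\mathbb Z[X_1,\dots,X_m]$, independent of $p$, with the following property. Let a tame type have exponents $x=(x_j)$ with $P(x)\not\equiv0\bmod p$. Then, for every semisimple $\bar\rho$ over a large finite field $\mathbb F$, the potentially crystalline deformation ring over $W(\mathbb F)$ of this type and weight $0$ is a domain or zero.*

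In loc. cit. the condition is on the base $p$ digits of the type. These are congruent to the $-x_j$, and we have absorbed signs, shifts and permutations into $P$.

### 2.2 A family of forms

Let $\tau'$ be a form induced from a Hecke character of a cyclic CM extension of degree $m$, linearly disjoint from $K$. It lifts by [AC]. The Galois representations of $\tau$ and $\tau'$ are irreducible on $G_K$. We now modify both forms in parallel, without changing whether they lift. "Large" always means large in terms of the earlier choices.

**Step 1.** Choose $p$ good for both, and a split place $w_0\nmid p$. Make a solvable base change, keeping $p$ good, after which:

- $E/E^+$ is unramified at all finite places;
- both residual representations are unramified;
- they and the mod $p$ cyclotomic character $\bar\epsilon$ are trivial above $p$ and $w_0$.

By keeping finitely many suitable places split, we ensure that $K$ gains no roots of unity. Apply Lemma 2.3 with the lift $1\oplus\epsilon^{-1}\oplus\dots\oplus\epsilon^{1-m}$ above $p$. Both forms now have weight $0$, are Steinberg above $w_0$ and its conjugate, and are unramified elsewhere.

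**Step 2.** Let $\mathcal S_0$ consist of the primes which are at most $2m+2$, ramify in $K$, or lie below $w_0$. Choose a new good prime $p\notin\mathcal S_0$. Let $L_0$ be the Galois closure of the field cut out over $K(\zeta_p)$ by the two residual representations.

By Kummer theory and Chebotarev's theorem, there is a prime $q_0$ split in $L_0$ modulo which every element of $\mathcal S_0$ has order divisible by a prescribed integer. Base change by $\mathbb Q(\zeta_{q_0})^+$. For a suitable integer, all places above $\mathcal S_0\cup\{q_0\}$ are then split over $E^+$. Moreover $\bar\epsilon$ and the residual representations are trivial at those which are not already Steinberg. The extension is totally ramified at $q_0$, so $p$ stays good and $K$ gains no roots of unity.

The fields $E$ and $K$ are now fixed. Let $L$ be the Galois closure of $K$ over $\mathbb Q$, of degree $n$. Choose a finite set $\mathcal U$ of split places of $E^+$, prime to $q_0$ and $\mathcal S_0$, which generates the class group of the torus $U(1)$.

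Call a monic polynomial of degree $m$ over $E$ *small* if its roots have absolute value $1$ in all complex embeddings, are integral outside $\mathcal U$, and have at most simple poles above $\mathcal U$. There are finitely many. Choose large primes $q_1,q_2,q_3$ which split completely in $LL_0$ and in the splitting fields of all small polynomials. Put $\mathcal S=\mathcal S_0\cup\{q_0,\dots,q_3\}$. By Lemma 2.3 we make both forms Steinberg at every place above $\mathcal S$.

**Step 3.** We add two places $v_1,v_2$ of degree one, with residue characteristics $p_i$ and inertial types
$$\rho_i=\theta_i\chi_i^{b_1}\oplus\theta_i^{-1}\chi_i^{b_2}\oplus\chi_i^{b_3}\oplus\dots\oplus\chi_i^{b_m},\qquad b_1=b_2 .$$
Here $\theta_i$ and $\chi_i$ are tame characters of prime orders $s_i\mid p_i+1$ and $t_i\mid p_i-1$.

Write $P$ as a polynomial in $d=X_1-X_2$ and $Y=(X_2,\dots,X_m)$. Let $P_J(d,Y)$ be its part of top degree $J$ in $Y$. Choose large primes $s_1\ne s_2$, split in $E_0$ and not $1$ modulo $m$. Then $P_J(d,\cdot)\neq0$ for every $d\in(-1,1)$ of denominator $s_1$ or $s_2$. Choose $b\in\mathbb Z^m$ with $b_1=b_2$ such that:

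(i) $P_J(d,b_2,\dots,b_m)\ne0$ for all these $d$;

(ii) the only linear relations among the $b_j$ with integer coefficients bounded by a large constant $c(m)$ are multiples of $b_1=b_2$.

For $t_i$ large, both conditions hold modulo $t_i$. The exponents $x$ of any Galois conjugate of $\rho_i$ satisfy $t_i^JP(x)\equiv l^JP_J(d,b_2,\dots,b_m)\bmod t_i$ for some $l$ prime to $t_i$. So $P(x)\ne0$, and for $p_i$ large Theorem 2.4 applies to *every* conjugate of $\rho_i$.

Let $\alpha_j\in L$ generate a power of a prime above $q_j$, for $j=1,2,3$. Their conjugates are multiplicatively independent. Let $L^*$ be the compositum of the finitely many extensions of $L$ of degree at most $(2m+2)m!$ which are unramified outside $\mathcal S$.

For $i=1$, and afterwards for $i=2$, choose a large prime $t_i$ which is good for both current forms. Then choose a degree one prime $\mathfrak P_i$ of $L$, of large norm $p_i$, such that:

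- $p_i\equiv-1\bmod s_i$, and $\mathfrak P_i$ splits completely in $L^*(\zeta_{t_i})$ and in the fields of the two residual representations modulo $t_i$;
- for $i=1$, the $t_1$-th power residue symbols of $\alpha_1$ and $\alpha_2$ are equal and non-trivial at $\mathfrak P_1$, and trivial at its other conjugates;
- for $i=2$, the $t_2$-th power residue symbols of $\alpha_1,\alpha_2,\alpha_3$ above $p_2$ are all trivial, except that of $\alpha_3$ at $\mathfrak P_2$, which is not; also $p_2$ is a primitive root modulo $t_1$.

These conditions are compatible. By [LP], the residual images have no composition factor of order $t_i$, so the Kummer extension is disjoint from the other fields. The congruences modulo $s_i$, and modulo $t_1$ when $i=2$, concern primes at which the other fields are unramified.

Let $v_i$ lie below $\mathfrak P_i$. Lemma 2.3 modulo $t_i$ gives both forms the local type $(\chi_i^{b_1}\otimes\mathrm{Sp}_2)\oplus\chi_i^{b_3}\oplus\dots\oplus\chi_i^{b_m}$ at $v_i$.

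The prime $s_i$ is good for these forms. Indeed, the first case of the proof of Lemma 2.5 below applies to them, and $[K(\zeta_{s_i}):K]$ is prime to $m$. Since $p_i\equiv-1\bmod s_i$, the first block modulo $s_i$ also has an irreducible lift of type $\theta_i\chi_i^{b_1}\oplus\theta_i^{-1}\chi_i^{b_1}$, as in [KW, §5]. Lemma 2.3 modulo $s_i$ therefore produces the type $\rho_i$.

Let $\mathcal A$ be the set of forms of weight $0$ which are unramified twists of Steinberg above $\mathcal S$, have a Galois conjugate of $\rho_i$ as type at $v_i$, and are unramified away from $\mathcal S$, $v_i$ and $\bar v_i$. Both modified forms belong to $\mathcal A$. It remains to show that if one member of $\mathcal A$ lifts, then all do.

### 2.3 The residual images

Fix $\pi\in\mathcal A$ and any prime $p$, and put $\bar r=\bar r_p(\pi)$.

**Lemma 2.5.** *The restriction of $\bar r$ to $G_L$ is irreducible.*

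*Proof.* Suppose it has a constituent $\bar r_1$ of dimension $0<k<m$. View $\psi=(\det\bar r_1)^m(\det\bar r)^{-k}$ as an idele class character of $L$.

At a place above $\mathcal S$ it is a power of $\bar\epsilon$, with bounded exponent. If $p\ne p_i,t_i$, its restriction to the units above $p_i$ has order dividing $t_i$, since $\theta_i$ and $\theta_i^{-1}$ occur together. At $\mathfrak P_i$ this restriction is $\chi_i$ raised to $m\sum_{j\in I}b_j-k\sum_j b_j$ for some $I$ of size $k$. It is non-trivial by (ii).

First suppose that, for some $i$, we have $p\neq p_i,t_i$ and $t_i\nmid p^n-1$. Take $\alpha=\alpha_1$ if $i=1$ and $\alpha=\alpha_3$ if $i=2$. In the product formula $\prod_w\psi_w(\alpha)=1$, the factor at $\mathfrak P_i$ has order $t_i$ and all others have order prime to $t_i$. This is impossible. The argument covers $p\in\{p_1,t_1\}$ with $i=2$, and $p\in\mathcal S\cup\{p_2\}$ with $i=1$.

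In the remaining case $t_1\mid p^n-1$ and $\bar r$ is Fontaine–Laffaille. On the units above $p$, the character $\psi$ is then a product of embeddings with bounded exponents. So the product formula for $\alpha_1$ and $\alpha_2$ reads
$$A_1\equiv A_2\equiv\zeta,\qquad A_j=q_j^{c_j}\prod_\sigma\sigma(\alpha_j)^{k_\sigma},$$
modulo a prime above $p$, where $\zeta$ has order $t_1$.

The $A_j$ lie in a finite set independent of $t_1$, and $p>t_1^{1/n}$ is large. Hence $A_1=A_2$, and this element is a unit. This forces all $k_\sigma$ to be equal, so $A_1=\pm1$, a contradiction. ∎

**Proposition 2.6.** *The group $H=\bar r(G_{K(\zeta_p)})$ is adequate.*

*Proof.* If $H$ is reducible, then $\bar r|_{G_K}$ is induced from a character of a cyclic extension $K'$ of degree $m$, because $m$ is prime. Choose $i$ with $p\ne s_i,p_i$. Inertia at $v_i$ gives an element $y$ of order $s_i$ which is inverted by a Frobenius element $\phi$. Both $y$ and $\phi^m$ lie in the abelian group $\bar r(G_{K'})$, yet $\phi^m$ inverts $y$. Hence $H$ is irreducible, which settles $p>2m+2$.

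Let $p\le2m+2$. If $H$ were monomial, its permutation action would be unramified outside $\mathcal S$, hence trivial on $G_{L^*}$. The decomposition group at $\mathfrak P_1$ would then be diagonal, whereas its image is non-abelian. So every abelian normal subgroup of $H$ is scalar.

By [LP, Theorem 0.2], $H$ has a normal subgroup of bounded index which, modulo scalars, is a product of simple groups of Lie type in characteristic $p$. It contains the element $x$ of order $t_1$ coming from inertia at $v_1$. Since $m$ is prime, its derived group $S$ is quasi-simple and irreducible. By Steinberg's theorems, $S$ acts through an $m$-dimensional representation of a simple algebraic group.

If this group had rank at most $m-3$, the ratios of the eigenvalues of $x$ would satisfy two independent bounded relations, contrary to (ii). So the rank is at least $m-2$, and $S$ is $\mathrm{SL}_m(q)$ or $\mathrm{SU}_m(q)$. Here $q$ is large because $t_1$ divides $|S|$.

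The index of $S$ in $H$ is prime to $p$. For large $q$, the group $H^1(S,\mathfrak{gl}_m)$ agrees with the rational cohomology of $\mathrm{SL}_m$ ([CPSK], [Av]), which vanishes. Also $H^1(S,k)=H^2(S,k)=0$, so $H^1(S,\mathfrak{gl}_m/k)=0$. Finally, a maximal torus of $S$ spans a Cartan subalgebra of $\mathfrak{gl}_m$, and its conjugates span $\mathfrak{gl}_m$. ∎

### 2.4 Connectedness of the Hecke algebra

Since $m$ is odd, there is a definite unitary group $G/E^+$ attached to a division algebra of degree $m$ ramified exactly above $\mathcal S$, and quasi-split at the other finite places [CHT, §3.3]. Let $U\subset G(\mathbb A_f)$ be maximal compact, and hyperspecial outside $\mathcal S$.

Let $\Theta_i$ be the representation of $\mathrm{GL}_m(\mathbb F_{p_i})$ corresponding to $\rho_i$. It has no self-twist, so it is irreducible on $\mathrm{SL}_m(\mathbb F_{p_i})$. The element $-1$ acts trivially on it. Choose a $U$-stable lattice $\Lambda\subset\Theta_1\otimes\Theta_2$ over a ring of cyclotomic integers $\mathcal O$, with an invariant totally positive hermitian form. Put
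$$M=\{f:G(E^+)\backslash G(\mathbb A_f)\to\Lambda \;:\; f(gu)=u^{-1}f(g)\text{ for }u\in U\}.$$
Let $\mathbb T\subset\mathrm{End}(M)$ be the $\mathcal O$-algebra generated by the Hecke operators at unramified split places. By base change and descent ([CHT, §3.3], [La]), the eigensystems $\mathbb T\to\mathbb C$ are those of the members of $\mathcal A$.

**Proposition 2.7.** *$\operatorname{Spec}\mathbb T$ is connected.*

*Proof.* An element $\gamma\in G(E^+)$ with small characteristic polynomial is central. Otherwise $E(\gamma)$ would be a maximal subfield of the division algebra which splits above $q_1$. This has two consequences.

- The stabilizers of points of $X=G(E^+)\backslash G(\mathbb A_f)/U$ are $\pm1$, so $M=\bigoplus_X\Lambda$.
- For $u\in\mathcal U$, the points $gt$ occurring in $(T_uf)(g)=\sum_tf(gt)$ are distinct in $X$. Here $T_u$ is the operator of $\mathrm{diag}(\varpi_u,1,\dots,1)$.

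Let $e\in\mathbb T$ be an idempotent. Hecke operators are normal, so $M=eM\oplus(1-e)M$ is an orthogonal decomposition for the positive definite trace form. A definite $\mathbb Z$-lattice has a unique decomposition into indecomposable orthogonal summands [Kn]. Hence $e$ preserves each copy of $\Lambda$. That is, $(ef)(g)=e(g)f(g)$ with $e(g)\in\mathrm{End}(\Lambda)$.

Since $e$ commutes with $T_u$ and the points $gt$ are distinct, $e(gt)=e(g)$. So $e(\cdot)$ is right invariant under $G(E_u^+)$. By strong approximation it is right invariant under $G^{\rm der}(\mathbb A_f)$. In particular $e(g)$ commutes with $\prod_i\mathrm{SL}_m(\mathbb F_{p_i})$, so it is $0$ or $1$. It is thus a function on the class group of $U(1)$. This group is generated by $\mathcal U$, so $e$ is constant. ∎

### 2.5 Proof of Theorem 2.1

By Proposition 2.7, any two members of $\mathcal A$ are joined by congruences and Galois conjugations. Let $\pi,\pi'\in\mathcal A$ be congruent modulo $p$. In view of Proposition 2.6, Theorem 2.2(c) applies if $p\in\mathcal S$, and Theorem 2.2(a) applies if $p\notin\mathcal S\cup\{p_1,p_2\}$.

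Let $p=p_i$. At $v_i$, choose lattices in both representations with semisimple reduction. They define points of a ring as in Theorem 2.4. This ring is a domain, so the Galois group of $W(\mathbb F)[1/p]$ permutes its geometric components transitively. After replacing $\pi$ by a conjugate, the two points lie on the same component. The change of lattice is immaterial after a finite extension [BLGGT, proof of Lemma 1.4.1].

At the other places above $p$, both representations are Fontaine–Laffaille. Away from $p$ they are either both potentially unramified or both Steinberg. The Steinberg deformation ring of the trivial representation is irreducible [Ta, Proposition 3.1]. So Theorem 2.2(b) applies.

Since $\tau'$ lifts, so does $\tau$. ∎

## 3 A converse theorem with cohomological twists

In this section $E$ is a CM field, $F=E^+$, $\mathbb A=\mathbb A_F$, and $m=2N-1\ge3$.

**Theorem 3.1.** *Let $\Pi=\otimes\Pi_w$ be an irreducible admissible representation of $\mathrm{GL}_N(\mathbb A_E)$, tempered everywhere, whose central character $\omega$ is trivial on $E^\times$. Suppose that infinitely many primes $\ell$ split completely in $E$ and have the following property. For every form $\tau$ on $\mathrm{GL}_m$ which is supercuspidal above $\ell$, the function $L(s,\tau\times\Pi)$ is entire, is bounded in vertical strips, and satisfies the standard functional equation.*

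*Then there is an isobaric automorphic $\sigma$ with $\sigma_w\simeq\Pi_w$ above every odd prime at which $E$ and $\Pi$ are unramified.*

### 3.1 Setup

Fix a large such $\ell$. Let $S$ consist of the places of $F$ above $\ell$ and $\infty$. Let $T$ consist of $S$, the places above $2$ and the ramified primes, and one more finite place $v_1$. It suffices to match $\sigma$ and $\Pi$ outside $T$, since $\ell$ and $v_1$ can be varied.

Let $\mathcal N$ and $\mathcal Z$ be the upper unipotent subgroup and the centre of $\mathrm{GL}_N$, and let $\psi$ be the standard generic character. We discard $\Pi_S$ and work with the space of Whittaker functions
$$\Pi'=C_c^\infty(\mathcal{ZN}(E_S)\backslash\mathrm{GL}_N(E_S),\omega\psi)\otimes\Pi^S .$$
Put $e=(0,\dots,0,1)$. For $x\in E^N\setminus0$ and $\varphi\in\Pi'$ define
$$U_x(\varphi)=\sum_{\gamma\in\mathcal N(E)\backslash\mathrm{GL}_N(E),\ e\gamma=x}\varphi(\gamma),\qquad\text{so that}\quad U_{x\gamma}(\varphi)=U_x(\gamma\varphi).$$

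Give the space $V=E^N\oplus E^N$ of row vectors the hermitian form $xy'^*+yx'^*$. Let $H$ be its similitude group, with multiplier $\lambda$, and let $P$ be the stabilizer of $L_0=0\oplus E^N$. Write $[v]$ for the class of $v$ in $V/L_0=E^N$, and $a(p)$ for the action of $p\in P$ on this quotient. Put
$$\mathbf m(a)=\mathrm{diag}(a,a^{*-1}),\qquad \varrho(p)=|\det a(p)|_E\,|\lambda(p)|_F^{-N},\qquad\varrho_s=\varrho^{\,s+(N-1)/2}.$$
We extend $\varrho$ to $H(\mathbb A)$ by the Iwasawa decomposition.

Let $I(s)$ be the space of smooth $f:H(\mathbb A)\to\Pi'$ with $f(ph)=\varrho_s(p)\,a(p)f(h)$, and put $W_f(h)=f(h)(1)$. Define $\tilde I(s)$ in the same way, from $a\mapsto\Pi(a^{*-1})$ and with the extra factor $\omega(\lambda(p))$. For an anisotropic $v\in V$, put
$$\Theta(v,f)=\sum_{\delta\in P(F)\backslash H(F)}U_{[v\delta^{-1}]}(f(\delta)).$$
Then $\Theta(v\gamma,f)=\Theta(v,\gamma f)$ for $\gamma\in H(F)$.

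The stabilizer $G$ of $v_0=(e,e)$ is the quasi-split unitary group in $m$ variables. The group $P(F)$ is transitive on anisotropic vectors, so $H(F)=P(F)G(F)$. Moreover $N_G=\{p\in P\cap G:a(p)\in\mathcal N\}$ is maximal unipotent in $G$. Hence
$$\Theta(v_0,gf)=\sum_{\gamma\in N_G(F)\backslash G(F)}W_f(\gamma g),\qquad g\in G(\mathbb A).\tag{3.1}$$

We quote the local theory of these Gelbart–Piatetski-Shapiro integrals from [MS] and [CW, Theorems 1.1, 1.2]. Let $v\notin S$. Let $W$ be a Whittaker function of a generic representation $\tau_v$ of $G(F_v)$, with base change $\tau_{E,v}$. Then $Z(W,f_s)=\int_{N_G\backslash G}WW_{f_s}$ is rational in $q_v^{-s}$. For a suitably normalized standard intertwining operator $M:I_v(s)\to\tilde I_v(1-s)$,
$$Z(W,Mf_s)=\omega_{\tau_v}(-1)^N\gamma(s,\tau_{E,v}\times\Pi_v)\,Z(W,f_s).\tag{3.2}$$
For unramified data $Z=L(s,\tau_{E,v}\times\Pi_v)/d_v(s)$, where $d_v(s)$ is an Asai factor of $\Pi_v$ at $2s$. The operator $M$ sends $d_v(s)f_s^\circ$ to $\tilde d_v(1-s)\tilde f^\circ_{1-s}$, where $f^\circ,\tilde f^\circ$ are the spherical sections.

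If $\tau_v$ is tempered, the integral converges for $\operatorname{Re}s>0$. Indeed, both factors are supported on a translate of the dominant cone of the torus. There the tempered bounds give $W\ll\delta^{1/2}$ and $W_{f_s}\ll\delta^{1/2}\|t\|^{-c\operatorname{Re}s}$ with $c>0$, up to logarithms, where $\delta$ is the modulus character.

### 3.2 A summation formula

We choose sections $f_s\in I(s)$ and $\tilde f_s\in\tilde I(s)$, place by place.

For $v\notin T$, take $d_v(s)f_s^\circ$ and $\tilde d_v(s)\tilde f_s^\circ$.

For $v\in T\setminus S$, take $\tilde f_{v}$ supported on the big Bruhat cell, and $f_{v,s}=M^{-1}\tilde f_{v,1-s}$. Up to a scalar, $M^{-1}$ integrates over this cell, so we can arrange $W_{f_{v,s}}(1)\not\equiv0$. After clearing denominators, both sections are Laurent polynomials in $q_v^{-s}$.

At $S$, take $\Xi_1\in C_c^\infty(G(F_S))$ and put $\Xi(g)=\int_{N_G}\Xi_1(ng)\psi(n)^{-1}dn$. Let $R=\{p\in P:a(p)\in\mathcal{ZN}\}$, with the character $\vartheta_s=\varrho_s\omega\psi$. We have $R\cap G=N_G$, and $R(F_S)G(F_S)$ is a locally closed submanifold of $H(F_S)$.

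For $\beta_1\in C_c^\infty(R(F_S))$, extend the function $rg\mapsto\int_{N_G}\beta_1(rn^{-1})\Xi_1(ng)\,dn$ to some $\xi\in C^\infty_c(H(F_S))$. Then $W_{f_{S,s}}(h)=\int_R\xi(rh)\vartheta_s(r)^{-1}dr$ defines an entire section, rapidly decreasing in vertical strips. Its restriction to $G(F_S)$ is $\beta(s)\Xi$, where $\beta=\int\beta_1\vartheta_s^{-1}$, and we take $\beta\not\equiv0$. Define $\tilde f_S$ and $\tilde\beta$ likewise.

Below, $C$ denotes constants which depend only on $E$ and $\Pi$. Let $A$ and $k$ be large integers, to be fixed in §3.3. For $\operatorname{Re}s=A$ and every $j$ we have
$$|U_x(f_s(h))|\ll(1+|s|)^{-j}\varrho(h)^A(\|h\|\operatorname{ht}x)^C .\tag{3.3}$$
The same holds for $\tilde f_s$ and for right derivatives at infinity.

To see this, it is enough to bound $U_e(a\varphi)$ by $\|a\|^C$. In that sum the last row of $\gamma a$ is fixed. The support of $\varphi$ bounds the simple roots of the torus part of $\gamma a$ at each place. So the Plücker coordinates of $\gamma$ are polynomially bounded at each place. There are thus polynomially many terms, and by the product formula each has polynomial size.

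Let $c=\otimes c_v$ be the following function on $G(F_S)$. Above $\ell$ it is a supercuspidal matrix coefficient, cut off to $|\det|=1$. At infinity it is a $K$-finite coefficient of a generic discrete series. We take the parameter so far from the walls that $c$ decays like a prescribed power of $\|g\|$ [Mi].

Put $F_s(h)=\int c(g)f_s(hg)\,dg$, and define $\tilde F_s$ likewise. For a large enough power, these satisfy (3.3) with $k+1$ derivatives. By genericity we can choose $c$ and $\Xi_1$ with $\int c\,\Xi\ne0$.

**Proposition 3.2.** *There is a function $\gamma_S(s)$, of polynomial growth on $\operatorname{Re}s=1-A$, with the following property. Let $\mu$ be entire and bounded in vertical strips. Let $v\in V$ and $h\in H(\mathbb A)$ satisfy $vh_S=v_0$. Then*
$$\int_{(A)}\mu(s)\tilde\beta(1-s)\,\Theta(v,hF_s)\,ds=\int_{(1-A)}\mu(s)\beta(s)\gamma_S(s)\,\Theta(v,h\tilde F_{1-s})\,ds .$$

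*Proof.* Using $H(F)$, we reduce to $v=v_0$ and $h=gh'$ with $g\in G(\mathbb A)$ and $h'\in H(\mathbb A^S)$. As a function of $g$, the difference of the two sides is left $G(F)$-invariant and of moderate growth. It is cuspidal because $c$ is. So it suffices to pair it with a factorizable vector $\phi$ in a cuspidal representation $\tau$ of $G(\mathbb A)$.

The pairing vanishes unless $\tau$ is generic and $\tau_S$ is the representation singled out by $c$, up to unramified twist above $\ell$. In that case the base change $\tau_E$ is a form, supercuspidal above $\ell$, and $\tau$ is tempered ([Mok], [Ca]).

Let $\gamma_S$ be the product of the factors $\omega_{\tau_v}(-1)^N\gamma(s,\tau_{E,v}\times\Pi_v)$ over $S$. It does not depend on $\tau$, because unramified twists at $w\mid\ell$ and $\bar w$ cancel.

Unfolding (3.1), we find that the two sides pair to
$$c_\phi\int_{(A)}\mu(s)\beta(s)\tilde\beta(1-s)J(s)\,ds,\qquad c_\phi\int_{(1-A)}\mu(s)\beta(s)\tilde\beta(1-s)\gamma_S(s)\tilde J(1-s)\,ds .$$
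The constant $c_\phi$ is the same in both. The functions $J$ and $\tilde J$ are the products of the local integrals outside $S$.

Each quotient $Z_v/L_v$ is holomorphic for $\operatorname{Re}s>0$. By (3.2) it is also holomorphic for $\operatorname{Re}s<1$, so it is a Laurent polynomial. By hypothesis and (3.2), $J$ is therefore entire, of polynomial growth in strips, and equal to $\gamma_S(s)\tilde J(1-s)$. We conclude by moving the contour. ∎

### 3.3 Construction of an automorphic function

Put $\varphi_0=\int_{(A)}X^s\tilde\beta(1-s)F_s(1)\,ds$. By Fourier inversion we can choose $X>0$ with $\varphi_0(1)\ne0$. Outside $T$, the vector $\varphi_0$ is the spherical vector of $\Pi$.

Let $\mathcal D$ be the set of $a\in\mathrm{GL}_N(\mathbb A_E)$ such that $x=ea_S^{-1}$ lies in $E^N$. It is dense and stable under left multiplication by $\mathrm{GL}_N(E)$. On $\mathcal D$ define the left invariant function
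$$\Phi(a)=U_x(a\varphi_0).$$

**Proposition 3.3.** *$\Phi$ extends to a continuous function of moderate growth on $\mathrm{GL}_N(E)\backslash\mathrm{GL}_N(\mathbb A_E)$.*

*Proof.* Any $a$ can be moved, by an element of $\mathrm{GL}_N(E)$ of polynomial height, so that $a_S$ is close to $1$. So we may assume that $a_S$ is close to $1$.

Write $a_\infty=\varsigma(x)\nu$, where $\varsigma$ is a fixed smooth map with $x\varsigma(x)=e$, and $e\nu=e$. Then $\Phi(a)$ equals
$$f(x)=U_x(\varsigma(x)\nu a^S\varphi_0).$$
Here $x$ is near $e$ at infinity and congruent to $e$ modulo a fixed high power $Q$ of $\ell$. We shall verify the hypothesis of Lemma A.1 for $f$, with $B$ a fixed power of $\|a^S\|$.

Let $Y$ be a large integer prime to $\ell$. Consider $v=(x,y)$ near $v_0$ at infinity, with $x,y\in e+QY^{-1}\mathcal O_E^N$. Choose $p_\infty(v)\in P(F_\infty)$, smooth in $(v,\nu)$, with $vp_\infty(v)=v_0$ and $a(p_\infty(v))=\varsigma(x)\nu$. Let $z=\mathrm{diag}(1,\lambda)\in P(F_{v_1})$, where $|\lambda|^{-1}=Z\geq1$. Put $p=p_\infty(v)\,\mathbf m(a^S)z$.

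For $Q$ large, $v$ is moved to $v_0$ above $\ell$ by an element fixing $F_s$ and $\tilde F_s$. So Proposition 3.2 applies with $h=p$ and $\mu(s)=X^s\varrho_s(p)^{-1}$. The term $\delta=1$ on the left is exactly $f(x)$.

*The other terms on the left.* Let $\operatorname{ht}\delta$ be the Plücker height of $L_0\delta$. The element $z$ multiplies each Plücker coordinate by a power of $\lambda$, and only the coordinate of $L_0$ by $\lambda^N$. By the product formula,
$$\varrho(z)=Z^N,\qquad\varrho(\delta z)\ll\varrho(z)\min\big((\operatorname{ht}\delta)^{-1},Z^{-2}\big)\quad(\delta\notin P(F)).$$
By (3.3), these terms contribute $O(BZ^{C-A}Y^C)$.

*The terms on the right.* Because of the support of $\tilde f_{v_1}$, only the big cell contributes. Its cosets $\delta_b$ are indexed by the skew-hermitian matrices $b$ over $E$, and $[v\delta_b^{-1}]=y-xb$. So the term of index $b$ has the form $\Psi_b(y-xb,v)$. Here $\Psi_b(x',v)$ is defined for rational $x'\neq0$ and *real* $v$.

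By (3.3), this term and its first $k$ derivatives in the second variable are
$$\ll BZ^{2NA}(\operatorname{ht}\delta_b)^{-A}(YZ\operatorname{ht}\delta_b)^C .$$
The terms with $\operatorname{ht}\delta_b>Z^{4N+2}$ again contribute $O(BZ^{C-A}Y^C)$.

Take $Z\asymp Y^{(2C+2)/A}$. Both errors are then $O(B/Y)$. The remaining terms, with their derivatives, sum to $O(BY^{C_1})$, where $C_1$ is *independent of $A$ and $k$*. Choose $k$ and $\varepsilon$ as in Lemma A.1 for the exponent $C_1+1$. The entries of the remaining $b$ have sizes and denominators $O(Z^C)$. Choose $A$ so large that the $k$-th power of this bound is $o(Y^\varepsilon)$.

Now average over $y$ against a smooth cutoff $\chi$. This does not change $f(x)$. Up to normalization, the term of index $b$ becomes
$$\sum_{x'}\chi(x'+xb)\,\Psi_b\big(x',(x,x'+xb)\big),\qquad x'\in e-xb+QY^{-1}\mathcal O_E^N .$$
The range of $x'$ depends only on $Y(x-e)/Q$ modulo the denominator of $b$. For a fixed range, the normalized sum is a smooth function of the real variable $x$, and the $C^k$-norms add up to $O(BY^{C_1+1})$. Expanding in characters of the residue class gives the hypothesis of Lemma A.1, in the variable $(x-e)/Q$.

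So $f$ extends continuously in $x$, both at infinity and at $\ell$, and is $O(B)$. The same argument applies to the difference of the functions $f$ for $\nu$ and $\nu'$, with $B|\nu-\nu'|$ in place of $B$. This gives joint continuity. ∎

### 3.4 Proof of Theorem 3.1

The function $\Phi$ is non-zero, since its Whittaker coefficient at $1$ is $\varphi_0(1)$. Outside $T$ it is spherical, with the Hecke eigenvalues of $\Pi$. After a convolution at $S$ it is smooth and of uniform moderate growth.

Take a minimal standard parabolic along which its constant term is non-zero. Let $\mathrm{GL}_{N_1}\times\dots\times\mathrm{GL}_{N_r}$ be the Levi subgroup. A translate of the normalized constant term is then cuspidal. Pair it, over the norm one part of the Levi, with a vector in a suitable cuspidal $\otimes\sigma_j$. This gives a non-zero continuous function $h$ on the split component $\mathbb R^r$.

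For $w\notin T$, let $D_{j,w}$ be translation by $\log q_w$ in the $j$-th variable. Let $P_{\sigma_j,w}$ and $P_{\Pi,w}$ be the Euler polynomials. The Hecke relations say that
$$\prod_jP_{\sigma_j,w}(tD_{j,w})\,h=P_{\Pi,w}(t)\,h .$$
So each $D_{j,w}^{\pm1}$ satisfies a monic polynomial on $h$.

Two places of distinct residue characteristics give a dense group of translations. Hence the translates of $h$ span a finite-dimensional space. This space contains an exponential, which satisfies the same relations. Therefore $\Pi$ agrees outside $T$ with $\boxplus_j\sigma_j|\cdot|^{z_j}$ for some $z_j$. ∎

## 4 Proof of the main theorems

### 4.1 Descent

**Proposition 4.1.** *Let $K/F$ be a Galois extension of totally real fields, and let $r$ be an irreducible $p$-adic representation of $G_F$. Suppose that either*

(a) *$r$ factors through $\mathrm{Gal}(K/F)$, or*

(b) *$r|_{G_K}$ is irreducible and attached to a regular algebraic essentially self-dual cuspidal representation.*

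*Then $r$ agrees at almost all places with a cuspidal representation over $F$. In case (b) this representation is regular algebraic.*

*Proof.* We normalize all Satake parameters to be unitary. By Brauer's theorem and solvable descent,
$$r=\sum_in_i\,\mathrm{Ind}_{K_i}^Fr_i ,\qquad F\subset K_i\subset K,$$
where $r_i$ corresponds to a tempered cuspidal $\pi_i$. In case (a) the $r_i$ are characters. In case (b) we write $1=\sum n_i\mathrm{Ind}\chi_i$ and take $r_i=r|_{G_{K_i}}\otimes\chi_i$.

Let $\mathcal B$ consist of $2$, $3$, $p$ and the primes at which $K$ or some $r_i$ ramifies. Take a prime $q\equiv3\bmod4$ outside $\mathcal B$. Put $E=F(\sqrt{-q})$ and $K_i'=K_iE$. The only roots of unity in $K_i'$ are $\pm1$. We base change $\pi_i$ to $K_i'$.

Let $\Pi_i$ be the tensor product of the local inductions of $\pi_i$ to $E$. Add trivial characters to it, so that its rank $N$ makes $m=2N-1\geq 7$ prime. Let $\ell$ split completely in $K_i'$, and let $\tau$ be a form supercuspidal above $\ell$. By Theorem 2.1, $\tau$ has a base change $\tau_{K_i'}$, compatible at every place. So $L(s,\tau\times\Pi_i)$ is $L(s,\tau_{K'_i}\times\pi_i)$ times a power of $L(s,\tau)$. Hence Theorem 3.1 applies to $\Pi_i$.

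It follows that $r|_{G_E}=\sum m_j\sigma_j$ outside $\mathcal B\cup\{q\}$, with distinct unitary cuspidal $\sigma_j$ and $m_j\in\mathbb Z$. The partial $L$-function of $r\otimes r^\vee$ over $E$ therefore has a pole of order $\sum m_j^2$ at $s=1$.

This pole is simple. In case (a) that is classical. In case (b), Brauer's formula and Rankin–Selberg theory give the order $\sum_{\chi_i=1}n_i=1$. So $r|_{G_E}$ agrees with a single cuspidal $\sigma$. Being Galois invariant, $\sigma$ descends to a cuspidal $\pi^{(q)}$ over $F$ [AC].

Fix $q_0$, and let $\eta_q$ be the character of $F(\sqrt{-q})/F$. The representations $\pi^{(q)}$ and $\pi^{(q_0)}$ have the same base change to $F(\sqrt{-q},\sqrt{-q_0})$. So they differ by a product of $\eta_q$ and $\eta_{q_0}$. Hence one of $\pi^{(q_0)}$ and $\pi^{(q_0)}\otimes\eta_{q_0}$ agrees with $r$ at all places outside $\mathcal B\cup\{q_0\}$ which split in $F(\sqrt{-q})$. If each of the two failed at some such unramified place, we could choose $q$ splitting both places. So one of them agrees with $r$ everywhere outside $\mathcal B\cup\{q_0\}$.

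It remains to find $\sigma_\infty$ in case (b). Let $\eta$ be a unitary Hecke character of $E$ of infinity type $(z/|z|)^{l_w}$, highly ramified at the bad places. Then $L(s,\sigma\otimes\eta)$ and $\prod_iL(s,\pi_i\otimes\eta)^{n_i}$ have the same finite part. The gamma factor of the second is the one prescribed by the Hodge–Tate weights of $r$.

The quotient of the two gamma factors has no zeros or poles for $\operatorname{Re}s\ge\frac12$. By the functional equations it has none for $\operatorname{Re}s\le\frac12$ either. So both factors have the same poles. Taking $l_w$ large of either sign, and the other $l_{w'}$ much larger, we read off the infinitesimal character of $\sigma_w$. It is the expected one. ∎

### 4.2 Proof of Theorem 1.2

By [PT, Theorems 1.7 and 2.1], the system is a sum of polarized systems, each having a member which satisfies (b). Proposition 4.1 gives the theorem.

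The system $H^3(X)$ of Corollary 1.3 is pure, regular and symplectic with multiplier $\epsilon^{-3}$. Its constituents are again symplectic, so their ranks are $4$ or $2+2$. ∎

### 4.3 Proof of Theorem 1.1

Outside the strip $0<\operatorname{Re}s<1$, the theorem follows from the known orders of the trivial zeros and of the pole. Let $s_0$ be a zero of $\zeta_F$ in the strip, of order $k$.

By Proposition 4.1(a), the Artin $L$-function of a non-trivial irreducible representation of a totally real Galois extension of $F$ is holomorphic for $\operatorname{Re}s>0$. Consequently
$$\operatorname{ord}_{s_0}\zeta_A\ge k\quad\text{for every totally real étale $F$-algebra }A\neq0.\tag{4.1}$$
We now transfer (4.1) to an arbitrary $K$. Let $n=[K:F]\ge2$.

Let $g\in\mathrm{GL}_n$ act on pairs (matrix, column vector) by $g(Y,u)=(gYg^{-1},gu)$. Put $\Delta(Y,u)=\det(u,Yu,\dots,Y^{n-1}u)$. The pairs with $\Delta\ne0$ and given characteristic polynomial $a$ form one free orbit, that of the companion pair $(X_a,e_1)$. For $a$ separable and $\phi$ a Schwartz function on adelic pairs, define
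$$I_a(\phi,s)=\int_{\mathrm{GL}_n(\mathbb A_F)}\phi\big(g(X_a,e_1)\big)\,|\det g|^s\,dg .$$

The centralizer of $X_a$ is the multiplicative group of $A_a=F[x]/(a)$, and the integral over it is a Tate integral. So $I_a$ converges for $\operatorname{Re}s>1$. For factorizable $\phi$ it is a partial zeta function of $A_a$ times finitely many local integrals, which converge for $\operatorname{Re}s>0$.

**Lemma 4.2.** *The series $\sum_aI_a(\phi,s)$ converges absolutely and locally uniformly for $\operatorname{Re}s>0$, $s\ne1$.*

*Proof.* The $a$ which contribute lie in a lattice. A separable matrix has a cyclic vector. So, by the Nullstellensatz, a power of the discriminant lies in the ideal generated by the coefficients of $\Delta(Y,\cdot)$.

Hence, at each place, a matrix $Y$ with polynomial $a$ can be written $gX_ag^{-1}$ with $g$ and $g^{-1}$ polynomially bounded in $\|Y\|$ and $|\operatorname{disc}a|^{-1}$. One takes $g=(u,Yu,\dots,Y^{n-1}u)$ for a suitable integral $u$. The implied constants are $1$ at almost all places.

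Thus $I_a$ is an integral of Tate integrals over a region of polynomial size. These grow polynomially in their data, locally uniformly in $s\ne0,1$. Since $\phi$ decreases rapidly in $Y$, the integral $I_a$ decreases rapidly in $a$. ∎

Let $\hat\phi$ be the Fourier transform of $\phi$ in the variable $Y$, for the trace form. Suppose that at some place both $\phi$ and $\hat\phi$ are supported where $\Delta(Y,u)\operatorname{disc}Y\neq0$. Poisson summation in $Y$ gives
$$\sum_{(Y,u)}\phi(g(Y,u))=\sum_{(Y,u)}\hat\phi(g(Y,u)),$$
and only separable cyclic pairs occur on either side. Integrate against $|\det g|^s$ over $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(\mathbb A_F)$, for $\operatorname{Re}s>1$, and continue by Lemma 4.2. We obtain
$$\sum_aI_a(\phi,s)=\sum_aI_a(\hat\phi,s),\qquad 0<\operatorname{Re}s<1.\tag{4.2}$$

We now choose $\phi$.

*Real places.* At each real place $v$, Lemma B.1 provides $\phi_v$ with two properties. First, $\hat\phi_v$ is supported on matrices with real eigenvalues. Second, $I_{a,v}(\phi_v,s_0)\ne0$ for an open set of polynomials $a$ with the signature of $K$ at $v$. By weak approximation, $K$ has a generator whose polynomial $a_0$ lies in all these open sets. Put $X=X_{a_0}$.

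*One special finite place.* Take an odd place at which $a_0$ is integral with unit discriminant and the additive character $\psi$ is unramified. There put
$$\phi_v(Y,u)=\psi(\varpi^{-2}\operatorname{tr}XY)\cdot\mathbf 1\big[(Y,u)\equiv(X,e_1)\bmod\varpi\big].$$
Its transform is supported where $(\varpi^2Y,u)\equiv(X,e_1)\bmod\varpi$, so the support condition for (4.2) holds. For $Y$ conjugate to $X$ we have $\operatorname{tr}XY=\operatorname{tr}X^2-\frac12\operatorname{tr}(Y-X)^2$. The phase is therefore constant on the orbit, and the local integral for $a_0$ is a non-zero constant.

*Other finite places.* At the remaining bad places, take the characteristic function of a small neighbourhood of $(X,e_1)$. Elsewhere take that of the integral pairs. Then $I_{a_0}(\phi,s)$ has the same order at $s_0$ as $\zeta_K$.

Only totally real algebras $A_a$ occur on the right of (4.2). By (4.1), the left side therefore vanishes to order at least $k$ at $s_0$.

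This remains true if, at one further finite place $w$, we multiply $\phi_w$ by the characteristic function of the condition that $Y$ has polynomial $\equiv a_0\bmod\varpi_w^j$. The left side then becomes the sum over $a\equiv a_0\bmod\varpi_w^j$. As $j\to\infty$ it tends to $I_{a_0}(\phi,s)$, uniformly near $s_0$, by Lemma 4.2. Hence $\operatorname{ord}_{s_0}\zeta_K\ge k$. ∎

## A Appendix: A continuity criterion

Write $\mathbf e(t)=e^{2\pi it}$.

**Lemma A.1.** *Given $n$ and $C$, there are $k$ and $\varepsilon>0$ with the following property. Let $\Omega\subset\mathbb R^n$ be a ball, $\Omega'$ a smaller concentric ball, $\ell$ a prime, and $f$ a function on $\Omega\cap\mathbb Z_{(\ell)}^n$. Suppose that for every large integer $Y$ prime to $\ell$,*
$$f(x)=\sum_\xi\mathbf e(Y\xi\cdot x)\,s_{Y,\xi}(x)+O(B/Y),\qquad x\in\Omega\cap Y^{-1}\mathbb Z^n .$$
*Here $\xi$ runs over the elements of $(\mathbb Q/\mathbb Z)^n$ of order at most $Y^\varepsilon$, and $\|s_{Y,\xi}\|_{C^k}\ll BY^C$. Then $f$ extends from $\Omega'\cap\mathbb Z_{(\ell)}^n$ to a continuous function on $\Omega'\times\mathbb Z_\ell^n$, which is $O(B)$.*

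*Proof.* We take $\varepsilon$ so small that there are at most $Y^{1/4}$ frequencies of order at most $Y^{2\varepsilon}$, and that they are $Y^{-1/4}$ apart.

*The coefficients are essentially unique.* Let $\kappa$ be a bump function of integral $1$ whose moments of degrees $1,\dots,k-1$ vanish. For $w\in\Omega'$, multiply the expansion by $Y^{-n/2}\kappa(Y^{1/2}(x-w))\mathbf e(-Y\xi_0\cdot x)$ and sum over $x$. By Taylor's formula and Poisson summation, the result is $s_{Y,\xi_0}(w)+O(B/Y)$, once $k$ is large. The same holds with orders up to $Y^{2\varepsilon}$ and norms $O(BY^{2C+1})$.

Let $t\le Y^{3\varepsilon}$ be prime to $\ell$. Comparing the expansions for $Y$ and $tY$ on $Y^{-1}\mathbb Z^n$ gives
$$s_{Y,\xi'}=\sum_{t\xi=\xi'}s_{tY,\xi}+O(B/Y)\quad\text{on }\Omega'.\tag{A.1}$$

*Only frequencies of $\ell$-power order matter.* Suppose that a prime $r\ne\ell$ divides the order of $\xi'$. Take for $t$ a power of $r$ between $Y^{2\varepsilon}$ and $Y^{3\varepsilon}$. Then every $t\xi$ has order prime to $r$, so the sum in (A.1) is empty. Hence $s_{Y,\xi'}=O(B/Y)$.

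Let $g_Y(w,z)=\sum\mathbf e(Y\xi\cdot z)s_{Y,\xi}(w)$, summed over the $\xi$ of $\ell$-power order. It is continuous on $\Omega'\times\mathbb Z_\ell^n$. We have shown that
$$f(x)=g_Y(x,x)+O(BY^{-1/2})\quad(x\in Y^{-1}\mathbb Z^n),\qquad g_{tY}=g_Y+O(BY^{-1/2}).$$

*Passage to the limit.* Fix a prime $r\ne\ell$. Then $g_{r^jY}$ converges uniformly as $j\to\infty$. Any fixed $Y'$ prime to $\ell$ is an admissible $t$ for $r^jY$ once $j$ is large. So the limits for $Y$, $YY'$ and $Y'$ coincide. Their common value $g$ is continuous and satisfies $f(x)=g(x,x)$. Starting from one fixed $Y$ shows that $g=O(B)$. ∎

## B Appendix: The real places

We keep the notation of §4.3, now over $\mathbb R$.

**Lemma B.1.** *Let $0<\operatorname{Re}s<1$ and $0\le2r\le n$. There is a Schwartz function $\phi$ such that $\hat\phi$ is supported on matrices with distinct real eigenvalues, and $I_a(\phi,s)\ne0$ for a non-empty open set of separable $a$ with exactly $r$ pairs of complex roots.*

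*Proof.* Since $I_a$ is continuous in $a$, one such $a$ is enough. Up to a constant, $I_a(\phi,s)$ is the integral of $\phi|\Delta|^{s-1}$ over the pairs with polynomial $a$, for the measure $dY\,du/da$.

Let $Y_0$ be block diagonal, with $r$ Jordan blocks of size $2$ and $n-2r$ blocks of size $1$. We take the eigenvalues of the blocks real and distinct. Let $u_0$ be the sum of the standard eigenvectors of the blocks.

For $Y$ near $Y_0$, the space $\mathbb R^n$ splits into $Y$-stable summands $V_j$ close to the blocks. Let $c_j$ be the mean eigenvalue on $V_j$. For $j\le r$, the operator $(Y-c_j)^2$ is a scalar $d_j$ on $V_j$. Let $e_j'$ be the projection to $V_j$ of the second basis vector of the block. Write the component of $u$ in $V_j$ as a multiple of $(Y-c_j)e'_j+x_je'_j$.

The functions $c_j,d_j,x_j$ are part of a coordinate system at $(Y_0,u_0)$, where $d_j=x_j=0$. The $c_j,d_j$ determine the characteristic polynomial, and
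$$|\Delta|=(\text{a smooth positive function})\cdot\prod_{j\le r}|x_j^2-d_j| .$$

The function $h(x)=(1+x^2)^{s-1}$ is not a polynomial. So there is $\kappa\ne0$ for which the oscillatory integral $\hat h(\kappa)=\int h(x)e^{i\kappa x}dx$ is non-zero. Put
$$\theta=\kappa\sum_{j\le r}x_j+\sum_jB_jc_j .$$

Consider the gradient of $\theta$ in $Y$ at the base point. On a block $\left(\begin{smallmatrix}c+y&*\\ *&c-y\end{smallmatrix}\right)$ we have $dx_j=dy$. So the diagonal blocks of size $2$ of the gradient are $\frac12\mathrm{diag}(B_j+\kappa,B_j-\kappa)$, and those of size $1$ are $B_j$. Its other blocks do not depend on the $B_j$. For $B_j$ far apart, the gradient therefore has distinct real eigenvalues. This persists on the support of a small bump function $\beta$ at $(Y_0,u_0)$.

Let $\phi_t=\beta e^{it\theta}$. Let $a_t$ be the polynomial with the same $c_j$ as $Y_0$ and with $d_j=-t^{-2}$. It has exactly $r$ pairs of complex roots. Substitute $x_j=x_j'/t$ and integrate by parts once in each $x_j'$. Since $h'$ is integrable, we get as $t\to\infty$
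$$|I_{a_t}(\phi_t,s)|=t^{r(1-2\operatorname{Re}s)}\big(|c_\beta\,\hat h(\kappa)^r|+o(1)\big).$$
Here $c_\beta$ is the integral of $\beta$, with a nowhere vanishing weight, over the remaining coordinates. It is non-zero for a suitable $\beta$.

By non-stationary phase, $\hat\phi_t$ is concentrated near $t$ times the set of gradients. Cutting it off there gives a function $\phi'_t$ whose transform has the required support, with $\phi_t-\phi_t'=O(t^{-\infty})$ in the Schwartz topology. The proof of Lemma 4.2 bounds $I_{a_t}$ by a Schwartz seminorm times a power of $|\operatorname{disc}a_t|^{-1}$, hence of $t$. Therefore $I_{a_t}(\phi'_t,s)\ne0$ for large $t$. ∎
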